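\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{geometry}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\muni}[1]{M^{\mathrm{uni}}_{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ent}{Ent}
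\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Layering of high-dimensional partitions:\\ oscillations, inequivalence of ensembles\\ and non-existence of uniform growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p_d(n)$ be the number of Young diagrams with $n$ boxes in a fixed, sufficiently large dimension $d$. We prove that for most $n$ every grand canonical measure gives the weight $n$ probability at most $\exp(-cn^{1-3/d})$, and that the weight does not obey the central limit theorem. It follows that $\log p_d(n)$ oscillates with amplitude at least of order $n^{1-3/d}$. Thus $p_d(n)$ is not eventually log-concave and has no asymptotic formula of Hardy--Ramanujan type. Oscillations of this kind were seen numerically for solid partitions by Destainville and Govindarajan. We also show that uniform random diagrams cannot be grown one box at a time, from whatever size one starts.

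These facts have a common cause. Nearly the whole surface of a grand canonical diagram is one microscopically flat facet, whose height is concentrated on two consecutive integers and advances through an infinite sequence of first order transitions.
\end{abstract}

\section{Introduction}

A $d$-dimensional \textit{Young diagram} is a finite set $\la\subset\BN_0^d$ that contains, with each of its points, all points of $\BN_0^d$ below it in the coordinatewise order. The points of $\la$ are called \textit{boxes}, and their number $N(\la)$ is the \textit{weight} of $\la$. For $d=2,3,4$ these are the ordinary, plane and solid partitions. We write $\CP_n$ for the set of diagrams of weight $n$, $p_d(n)$ for its size and $\muni{n}$ for the uniform measure on it. The uniform measures are usually studied through their mixtures, the \textit{grand canonical} measures
\begin{equation}\label{gc}
\BP_t\{\la\}=Z(t)^{-1}\ee^{-tN(\la)},\qquad t>0.
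\end{equation}

In low dimension these objects depend smoothly on $n$ and $t$. The formulas of Hardy and Ramanujan \cite{HR} and of Wright \cite{Wright} express $\log p_2(n)$ and $\log p_3(n)$, up to $o(1)$, through powers of $n$ and $\log n$. Both sequences are eventually log-concave \cite{DeSalvo-Pak,OPR}. For $d=2$ the weight is asymptotically normal under $\BP_t$, and a suitable $t$ makes $\BP_t[N=n]$ of order $n^{-3/4}$. This is the basis of Fristedt's conditioning device \cite{Fristedt} and of the \textit{equivalence of ensembles} in Vershik's statistical mechanics of partitions \cite{Vershik}. Yakubovich \cite{Yakubovich} constructed a growing random partition which is uniform on each level it visits, derived from it an equivalence theorem for monotone functionals, and asked whether there is such a process adding a single box at each step.

For $d\ge4$ no generating function is known, the one proposed by MacMahon being wrong \cite{Atkin}. It is known that $\log p_d(n)$ has order $n^{1-1/d}$ \cite{Bhatia}, and explicit constants are given in \cite{Dai,Oganesyan,Yeliussizov}. Finer information comes from simulations, see \cite{DG,Mondal}. In particular, Destainville and Govindarajan \cite{DG} found in $\log p_4(n)$ an unexpected small term periodic in $n^{1/4}$, and named faceting as one of its possible sources. As far as we know, no such effect has been proved in any dimension.

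\smallskip

In this paper we show that the whole low-dimensional picture fails when $d$ exceeds an absolute constant. The ensembles are not equivalent: on a set of integers $n$ whose lower density tends to $1$ as $d\to\infty$,
\[
\sup_{t>0}\BP_t[N=n]\le\exp\bigl(-cn^{1-3/d}\bigr),
\]
and along a sequence $t\downarrow0$ the distribution of $N$ splits into two distant halves (Theorem~\ref{th:inequivalence}). Consequently $\log p_d(n)$ cannot be approximated within $o(n^{1-3/d})$ by a concave function, nor by any finite combination of powers and logarithms (Corollary~\ref{cor:oscillation}). Finally, the high-dimensional version of Yakubovich's question has a negative answer: no increasing sequence of random diagrams has the marginals $\muni{n}$ for all large $n$ (Theorem~\ref{th:no-growth}).

The mechanism is as follows. A typical grand canonical diagram is close to a simplex $\{x_1+\dots+x_d<H\}$ together with a random half of the next layer (Theorem~\ref{th:facet}). The height $H$ is concentrated on two consecutive values (Theorem~\ref{th:two-point}). As $t$ decreases it jumps by one, and each jump adds a whole layer of boxes. These jumps account for nearly all the growth of $N$, so most values of $N$ are skipped.

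Facet formation and layering are well studied for solid-on-solid surfaces over a planar box at low temperature \cite{BSS,Ioffe-Shlosman}. Our model has no temperature, and no boundary condition holds its surface flat, so those results do not apply. The dimension serves as the large parameter instead. We use the approximation method of Sapozhenko \cite{Sapozhenko} and the shift transformation of Galvin and Kahn \cite{Galvin-Kahn}; see \cite{Peled} for their use for height functions and \cite{JPS} for down-sets in a grid of fixed side. We need a weighted version of this argument with the sharp constant, because the facet is only slightly larger than a critical droplet. We also use Sheffield's cluster swapping \cite{Sheffield} and the decorrelation by random conditioning of \cite{Montanari,RT}.

\smallskip

Section~\ref{sec:weight} determines the typical weight. Section~\ref{sec:regions} treats the geometry of contours, and Section~\ref{sec:droplets} bounds their probabilities. The facet is described in Section~\ref{sec:facet}. The main results are derived in Sections~\ref{sec:ensembles} and~\ref{sec:growth}, and Section~\ref{sec:remarks} lists what is left open. Appendix~\ref{sec:appA} proves an entropy estimate used in Section~\ref{sec:weight}, and Appendix~\ref{sec:appB} collects the notation.

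\section{The grand canonical measure and the typical weight}\label{sec:weight}

Throughout we fix a small $\eps>0$, then a dimension $d\ge d_0(\eps)$, and only then let $t\downarrow0$ or $n\to\infty$. The letter $C$ and the symbol $O$ refer to absolute constants. The positive constants $c,\delta$ and the symbol $O_d$ may depend on $d$ and $\eps$. The values of $C$ and $c$ change from line to line.

The \textit{level} of $x\in\BZ^d$ is $|x|=\sum_ix_i$. Let $V_k$ be the set of points of $\BN_0^d$ of level $k$, and put
\begin{equation}\label{scales}
a_k=|V_k|=\binom{k+d-1}{d-1},\qquad h=\frac{(d-1)\log2}{t},\qquad a=\frac{h^{d-1}}{(d-1)!}.
\end{equation}

Diagrams form a distributive lattice on which $N$ is modular. By the FKG inequality \cite{FKG}, increasing events are positively correlated under $\BP_t$, and their probabilities do not increase in $t$. We also use the four functions theorem \cite{AD}: if $f_1,\dots,f_4\ge0$ satisfy $f_1(\la)f_2(\la')\le f_3(\la\cap\la')f_4(\la\cup\la')$ for all $\la,\la'$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. Both facts extend from finite lattices by truncation.

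We need $\log p_d(n)$ with relative accuracy $o(1/d)$. A \textit{face} of direction $i$ of a down-set $\xi$ is a pair $x\in\xi$, $x+e_i\notin\xi$. For a down-set of a cube $\{0,\dots,b\}^m$, the number $F_i$ of such pairs inside the cube is determined by the trace of $\xi$ on the boundary of the cube. For $m=2$ the number of down-sets with a given boundary trace is at most
\begin{equation}\label{planar}
\binom{F_1+F_2}{F_1}\le\ee^{w_1F_1+w_2F_2}\qquad\text{whenever }\ee^{-w_1}+\ee^{-w_2}\le1.
\end{equation}
The following counterpart for large $m$ is proved in Appendix~\ref{sec:appA}.

\begin{lemma}\label{lem:cube}
Let $m$ be large and $\beta_m=\log2+m^{-41/40}$. For every $b$, at most $\exp(\beta_mF/m+m)$ down-sets of $\{0,\dots,b\}^m$ have a given boundary trace, where $F=F_1+\dots+F_m$.
\end{lemma}

\begin{proposition}\label{prop:count}
For all large $n$,
\[
\log p_d(n)\le\bigl(1+2d^{-1.01}\bigr)\frac{d\log2}{(d!)^{1/d}}\,n^{1-1/d}.
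\]
\end{proposition}

\begin{proof}
Put $m=\lceil d^{0.99}\rceil$ and $\beta=\beta_m$. Call $w\in\BR_+^d$ \textit{admissible} if $\sum_i\min(w_i,\beta/m)\ge\beta$, or if $\ee^{-w_i}+\ee^{-w_j}\le1$ for some $i\ne j$. In the first case $\sum w_iF_i$ is at least $\beta/m$ times the sum of the $m$ smallest $F_i$. Cut a $d$-dimensional cube of side $s$ into slices of dimension $m$ or $2$, and apply Lemma~\ref{lem:cube} or \eqref{planar}. For admissible $w$, this shows that at most
\begin{equation}\label{admissible}
\exp\Bigl(\sum_iw_iF_i+m(s+1)^{d-m}\Bigr)
\end{equation}
down-sets of the cube have a given boundary trace.

Let $\CK$ be the set of vectors that are not admissible. If one coordinate of $w\in\CK$ equals $z>d$, the others are at most $2\ee^{-z}$. Sorting the remaining vectors by the number $j$ of coordinates above $\beta/m$, we get
\begin{equation}\label{volK}
\vol\CK\le\sum_{j<m}\binom dj d^j\frac{(\beta(1-j/m))^{d-j}}{(d-j)!}+d\int_d^\infty(2\ee^{-z})^{d-1}\dd z\le\Bigl(1+\frac1d\Bigr)\frac{\beta^d}{d!}.
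\end{equation}
Indeed, the $j$-th summand is at most $(d^3\beta^{-1}\ee^{-(d-m)/m})^j\beta^d/d!$. For $z$ with positive coordinates let $\rho(z)$ be the least $\rho$ such that $\rho z$ is admissible. This function is homogeneous of degree $-1$, does not increase in any coordinate, and is at most $1/\min_i z_i$.

Let $b=\lceil n^{(1+1/(8d))/(4d)}\rceil$ and $R=b^4$. Divide $\CP_n$ into classes according to the part of the diagram outside $\{0,\dots,R\}^d$, and to its traces, inside this cube, on the hyperplanes $x_i=j$ with $j\le b^3$ or $b^2\mid j$. The boxes with $x_i\ge R$ lie on at most $n/R$ lines parallel to $e_i$, so they can be chosen in
\begin{equation}\label{far}
\exp\bigl(O_d(nR^{-1}\log n)\bigr)
\end{equation}
ways. Each of the $O_d(b^3)$ traces is given by $(R+1)^{d-2}$ heights. So there are $\exp(o(n^{1-1/d}))$ classes.

Within a class it remains to fill cubes of side $b^2$ whose lowest corners $z$ have all coordinates at least $b^3$. We apply \eqref{admissible} to each of them with $w=\rho(z)z$, so that $w_i\le b$. The additive terms in \eqref{admissible}, and the faces shared by several cubes, contribute $O_d(b^3R^{d-2})=o(n^{1-1/d})$ to the exponent.

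Take any $\la$ in the class and put $\tilde\la=\la+[0,1]^d$. A face of direction $i$ in the cube with corner $z$ is a unit piece $f$ of the boundary of $\tilde\la$, whose points satisfy $z\le y\le(1+2/b)z$. Hence
\[
w_i\le(1+2/b)\int_f\rho(y)y_i\,\dd y=(1+2/b)(d-1)\int_{\operatorname{cone}(f)}\rho,
\]
where the cone has its apex at the origin. These cones do not overlap and lie in $\tilde\la$. Since $\vol\{\rho>s\}=s^{-d}\vol\CK$, we have
\[
(d-1)\int_{\tilde\la}\rho\le(d-1)\int_0^\infty\min\bigl(n,s^{-d}\vol\CK\bigr)\dd s=d(\vol\CK)^{1/d}n^{1-1/d}.
\]
The claim now follows from \eqref{volK}.
\end{proof}

\begin{corollary}\label{cor:weight}
If $t$ is small and $|d!\,n/h^d-1|>\eps$, then $\BP_t[N=n]\le\exp(-c(h^{d-1}+tn))$.
\end{corollary}

\begin{proof}
The levels below $\lfloor h\rfloor$ together with any subset of $V_{\lfloor h\rfloor}$ form a diagram. This gives $\log Z(t)\ge(1+o(1))h^{d-1}\log2/d!$. For $n=xh^d/d!$, Proposition~\ref{prop:count} then yields
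\[
\log\BP_t[N=n]\le\frac{h^{d-1}\log2}{d!}\bigl(\Psi(x)+o(1)\bigr),\qquad\Psi(x)=(1+2d^{-1.01})\,d\,x^{1-1/d}-(d-1)x-1,
\]
uniformly in $x$. The function $\Psi$ is concave, $\Psi(1)>0$, and $\Psi(x)\to x-x\log x-1$ as $d\to\infty$. So $\Psi(1\pm\eps)<0$, and $\Psi(x)\le-c(1+x)$ for $|x-1|>\eps$.
\end{proof}

\section{Regions and their approximations}\label{sec:regions}

Fix $k$. Let $X$ and $Y$ be the sets of points of $\BZ^d$ of levels $k$ and $k+1$, and let $\Gamma$ be the $d$-regular bipartite graph joining $x\in X$ to each $x+e_i$. We write $\Gamma(K)$ for the set of neighbors of a set $K$. The graph distance is the $\ell^1$ distance, and a ball of radius $s$ has at most $d^{s+1}$ vertices. A set is \textit{$s$-linked} if it is connected by steps of length at most $s$.

\begin{definition}
A \textit{region} is a finite non-empty set $W=A\cup G$, with $A\subset X$ and $G\subset Y$, such that $W$ and its complement are connected and
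\[
G=\Gamma(A),\qquad A=\{x\in X:\Gamma(x)\subset G\}.
\]
Its \textit{boundary} consists of the edges between $G$ and $X\setminus A$, and its \textit{rim} is the set of their ends in $G$. We put $g=g(W)=|G|-|A|$.
\end{definition}

The boundary edges of direction $i$ end at the points of $G\setminus(A+e_i)$, so there are exactly $g$ of them. If $u=e_i-e_j$ and $y\in G$, $y-u\notin G$, then $y-e_i\notin A$. Hence
\begin{equation}\label{lines}
G\setminus(G+u)\text{ lies in the rim and has at most $g$ points.}
\end{equation}
In particular, at most $g$ lines parallel to $u$ meet $G$.

\begin{lemma}\label{lem:geometry}
The rim of a region is $2$-linked, $g\ge d-1$, and $\diam W\le5g/d$.
\end{lemma}

\begin{proof}
The first claim follows by Tim\'ar's argument \cite{Timar}. The graph $\Gamma$ is the maximal abelian cover of the graph with two vertices and $d$ parallel edges. Its cycle space is therefore generated by the commutators of generators, which are hexagons. Suppose that the boundary splits into two non-empty parts and no hexagon meets both. Then every hexagon, hence every cycle, has an even number of edges in each part. But $W$ and its complement are connected, so some cycle has exactly one edge in each part. This contradiction proves the claim, since any two $Y$-vertices of a hexagon are at distance $2$.

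The inequality $|S+S'|\ge|S|+|S'|-1$ for finite non-empty subsets of $\BZ^d$ gives $g\ge d-1$. Let $x,x'\in A$ be at distance $2s$. There is a set $J$ of at most $d/2$ indices such that $\sum_{i\in J}(x_i-x_i')=\pm s$. As $A$ is $2$-linked, the function $\sum_{i\in J}x_i$ divides it into at least $s+1$ slices. Adding $\{e_i:i\notin J\}$ to the slices gives disjoint subsets of $G$, each larger than its slice by at least $d/2-1$. Thus $g\ge(d/2-1)(s+1)$, and the last claim follows.
\end{proof}

We now give weights to the edges. Let $r=\lceil10\log_2d\rceil$, and split $\{1,\dots,d\}$ into sets $J_0,\dots,J_r$ whose sizes differ by at most one. Define the convex set
\begin{equation}\label{S}
\CS=\Bigl\{w\in\BR^d:\ \sum_iw_i=1,\ \ d^{-3}\le w_i\le d^{-3/4}\text{ for all }i,\ \ \sum_{i\in J_s}w_i\ge\frac1{2r}\text{ for all }s\Bigr\}.
\end{equation}
For $w$ uniform on the standard simplex, $\BP[w_i>z]=(1-z)^{d-1}$, and each sum over $J_s$ has variance at most $1/d$. So $\CS$ occupies a fraction at least $1-\eps/2$ of the simplex.

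A \textit{field} is a map $w:X\cup Y\to\CS$ whose coordinates change by at most $d^{-6}$ along each edge. It gives the edge $(y-e_i,y)$ the weight $w_i(y)$. The total weight of the edges at a vertex is $1$ in $Y$ and at least $1-d^{-2}$ in $X$. Let $\Delta(W)$ be the total weight of the boundary of $W$. Then
\begin{equation}\label{divergence}
\Delta(W)\ge g/d^2,\qquad g-\Delta(W)=\sum_{x\in A}\Bigl(\sum_iw_i(x+e_i)-1\Bigr).
\end{equation}
For the uniform field $w_i=1/d$ we have $\Delta(W)=g$.

A pair $(A^+,G^-)$ \textit{approximates} $W$ if $A\subset A^+\subset X$, $G^-\subset G$, and the graph $Q$ formed by the edges between $A^+$ and $Y\setminus G^-$ has all degrees at most $\sqrt d$. The point of the next lemma is that the cost of an approximation is small compared with $\Delta$, which may be much smaller than $g$.

\begin{lemma}\label{lem:approx}
Fix a field, a vertex $o\in Y$ and numbers $g$ and $D\ge d-1$. Let $\mu$ be a finite measure on the regions with $o\in G$, $g(W)=g$ and $\Delta(W)\le D$. Then one pair $(A^+,G^-)$ approximates a set of regions that carries at least a fraction $\ee^{-D/100}$ of $\mu$.
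\end{lemma}

\begin{proof}
We may assume that $g\le d^2D$. We predict $W$ from its trace on a sparse lattice, then correct the prediction, and finally count the possible outcomes.

\smallskip\noindent\textit{The prediction.} Choose $c\in\{0,1\}^r$ uniformly at random, and let $\Lambda$ be the set of $y\in Y$ with $\sum_{i\in J_s}y_i\equiv c_s\pmod2$ for $s=1,\dots,r$. For each vertex $z$ choose independently indices $i_s\in J_s$, $0\le s\le r$, with probabilities proportional to $w_i(z)$. Walk from $z$ as follows. If $z\in X$, first make the step $e_{i_0}$. Then, for each $s$ whose parity condition fails, make the steps $-e_{i_s}$ and $e_{i_0}$. The walk has at most $2r+1$ steps and ends at a point $\pi(z)\in\Lambda$. Put $W'=\{z:\pi(z)\in W\}$.

Consider an edge of direction $i$ and weight $\omega$. The starting point of a walk through it is determined by the side, $X$ or $Y$, on which the walk starts, by the set of failed parities, by the indices and by the number of the step. The set of failed parities is uniform. The probability of given indices changes by a factor at most $2$ within distance $2r+1$, and at the edge itself $i$ is among the indices with probability at most $2r\omega$. So on average at most $2\cdot2\cdot(2r+1)\cdot2r\omega\le24r^2\omega$ walks use the edge. A walk from $W\triangle W'$ crosses the boundary, whence $\BE|W\triangle W'|\le24r^2D$.

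Fix $u=e_i-e_j$ with distinct $i,j\in J_0$, and let $T=\Lambda\cap(G\triangle(G+u))$. Since $\Lambda+u=\Lambda$ and $G$ is finite, $T$ determines $G\cap\Lambda$, hence $W'$. By \eqref{lines}, $\BE|T|\le2gd^{-10}$. By Markov's inequality and Fubini's theorem we can fix $c$ and all the indices so that the regions with
\begin{equation}\label{good}
|W\triangle W'|\le72r^2D,\qquad|T|\le6gd^{-10}
\end{equation}
carry at least a third of $\mu$. From now on we consider only these regions.

\smallskip\noindent\textit{The corrections} are made in three rounds.
\begin{enumerate}
\item Start with $G_1=W'\cap Y$. While some $x\in A$ has more than $\sqrt d$ neighbors outside $G_1$, mark $x$ and add $\Gamma(x)$ to $G_1$.
\item Start with the set $A_1\supset A$ of all $x\in X$ with at most $\sqrt d$ neighbors outside $G_1$. While some $y\in Y\setminus G$ has more than $\sqrt d$ neighbors in $A_1$, mark $y$ and remove $\Gamma(y)$ from $A_1$.
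\item Start with the set $G^-\subset G$ of all $y\in Y$ with more than $\sqrt d$ neighbors in $A_1$. While some $x\in A$ has more than $\sqrt d$ neighbors outside $G^-$, mark $x$ and add $\Gamma(x)$ to $G^-$.
\end{enumerate}
Let $A^+$ be the set of $x\in A_1$ with at most $\sqrt d$ neighbors outside $G^-$. Then $(A^+,G^-)$ approximates $W$, and it is determined by $W'$ and the marks of the three rounds.

Each mark removes more than $\sqrt d$ points from $G\setminus G_1$, $A_1\setminus A$ or $G\setminus G^-$. The first set initially has at most $72r^2D$ points. A point of the second is joined to $G_1$ by edges of total weight at least $1/2$, and each of these edges is a boundary edge or ends in $W'\setminus W$. So the second set initially has at most $2(1+72r^2)D$ points. A point of the third set has at most $\sqrt d$ neighbors in $A$, so its boundary edges weigh at least $1/2$, and there are at most $2D$ such points. Altogether there are at most $M=\lceil Cr^2D/\sqrt d\,\rceil$ marks.

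\smallskip\noindent\textit{The count.} The last point $o'$ of $G$ on the ray from $o$ in direction $u$ belongs to the rim, and it has at most $g+1$ possible positions. The rim is $2$-linked and has at most $dg$ points, so it can be toured from $o'$ by a walk of length at most $4dg$. The set $T$ lies within distance $2$ of the rim. If $|T|=\tau\ge1$, list its points in the order of the tour. Their successive differences form a vector in $\BZ^{d\tau}$ of $\ell^1$ norm at most $Cdg$, and there are at most $(Cg/\tau)^{d\tau}$ such vectors. By \eqref{good} this leaves at most $\exp(gd^{-8})\le\exp(Dd^{-6})$ possibilities for $T$, hence for $W'$.

Let $\Sigma$ consist of $o'$ and of the ends of all edges leaving $W'$. Every point of $\Sigma$ and every mark is within distance $2$ of the rim or of $W\triangle W'$, and so within distance $2r+3$ of the rim.

Conversely, the ball of radius $4$ around a rim vertex $y$ contains a mark or a point of $\Sigma$. Otherwise it would contain no marks and lie wholly outside or wholly inside $W'$. In the first case a neighbor $x\in A$ of $y$ would end round 1 with no neighbor in $G_1$. In the second case take a neighbor of $y$ outside $A$, and a neighbor $y'\notin G$ of that vertex. Then $y'$ would end round 2 with all its neighbors in $A_1$. Both outcomes contradict the stopping rules.

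Therefore the marks together with $\Sigma$ form a $3r$-linked set. All marks are found by scanning the balls of radius $3r$ around the points of $\Sigma$ and around the marks found so far. The scan produces a string of length at most $(|\Sigma|+M)d^{3r+1}\le Dd^{6r}$ with at most $M$ non-zero entries, each naming a non-empty set of rounds. There are at most $(7\ee Dd^{6r}/M)^M\le\exp(Cr^4D/\sqrt d)$ such strings. The total number of pairs is thus at most $\frac13\ee^{D/100}$.
\end{proof}

\section{Droplets and islands}\label{sec:droplets}

Given a diagram $\la$, call a point of $\BZ^d$ \textit{vacant} if it lies in $U(\la)=\BN_0^d\setminus\la$, and \textit{occupied} otherwise. The occupied points form a down-set of $\BZ^d$. A point is \textit{free} if all its lower neighbors are occupied and all its upper neighbors are vacant. Given all other levels, the free points of one level are occupied independently with probability $1/(1+\ee^t)$.

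Let $K$ be a \textit{cluster}, that is, a maximal $2$-linked set of vacant vertices of $X$. Take the connected set $\Gamma(K)\cup\{x\in X:\Gamma(x)\subset\Gamma(K)\}$ and add all finite components of its complement. The result is a region $W(K)\subset\BN_0^d$ whose rim lies in $\Gamma(K)$. By the maximality of $K$,
\begin{equation}\label{fits}
\text{each boundary edge joins an occupied vertex of $X$ to a vacant vertex of $Y$.}
\end{equation}
Before the finite components are added, distinct clusters give disjoint connected sets. So their regions are nested or disjoint. The maximal ones among these regions are the \textit{droplets} of level $k$.

A droplet is \textit{giant} if $|A|>(1-\eps)a$, and \textit{minor} otherwise. Let $\CT_k$ be the collection of giant droplets of level $k$. The region $W(K)$ increases with $K$, and $K+e_1$ is vacant, so $\CT_k\ne\varnothing$ implies $\CT_{k+1}\ne\varnothing$. Exchanging the roles of $X$ and $Y$, and of vacant and occupied points, we construct \textit{islands} in the same way from the finite clusters of occupied vertices of $Y$.

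Droplets are removed by the following operation. Let $W$ be a droplet of $\la$, and let $A+e_i\subset E\subset G$. The \textit{raised} diagram $\la^E$ is obtained by occupying the lowest vacant point on each line parallel to $e_i$ that meets $E$.

Let us check that it is a diagram. Denote by $\phi(y)$ the level of the lowest vacant point on the line through $y\in Y$. The down-set condition says that $\phi(y')\le\phi(y)+1$ for $y'=y-e_i+e_j$. It can only be broken if $y'\in E$ and $y\notin E$. But then $(y-e_i,y')$ is a boundary edge, and $\phi(y')\le k+1\le\phi(y)$ by \eqref{fits}.

Again by \eqref{fits}, $\phi(y)=k+1$ for $y\in G\setminus(A+e_i)$. Hence
\begin{equation}\label{free}
\text{each $y\in G\setminus(A+e_i)$ is free in $\la^E$, and is occupied exactly when $y\in E$.}
\end{equation}
On level $k$, raising only occupies some vacant points of $A$. So it preserves all the other droplets of this level and creates new ones only inside $W$.

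\begin{lemma}\label{lem:Peierls}
Let $t$ be small. Fix a field and $o,g,v$ and $D\ge d-1$. Let $\CE$ be a set of diagrams, each having a droplet of level $k$ with $o\in G$, $|G|=v$, $g(W)=g$ and $\Delta(W)\le D$. Let $\CE'$ be an event determined by level $k$ that contains all diagrams obtained by raising these droplets. Then
\[
\BP_t[\CE]\le\BP_t[\CE']\,\ee^{tv}\,2^{-g+0.8D}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx} there is $\CE_1\subset\CE$ with $\BP_t[\CE_1]\ge\ee^{-D/100}\BP_t[\CE]$, on which the droplet is approximated by a fixed pair $(A^+,G^-)$. The set
\[
\CC=(A^+\setminus A)\cup(G\setminus G^-)
\]
is a vertex cover of $Q$. It is a minimal one, because each vertex of $G$ has a neighbor in $A$, and each vertex of $X\setminus A$ has a neighbor outside $G$. Its size $\kappa=g-|G^-|+|A^+|$ is constant on $\CE_1$. An edge outside $Q$ that meets $\CC$ is a boundary edge and has only one end in $\CC$. Such edges have total weight at least $1-d^{-2}-d^{-1/4}$ at each vertex of $\CC$. Thus $\kappa\le1.01D$.

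Let $\nu$ be the size of a maximum matching in $Q$. We prove two bounds, useful for small and for large $\nu$. Both use $\BP_t\{\la\}\le\ee^{tv}\BP_t\{\la^E\}$.

By K\"onig's theorem $Q$ has a vertex cover of size $\nu$. A minimal cover is determined by its intersection with this one, so at most $2^\nu$ droplets occur. For each of them and a fixed $i$ there are $2^g$ sets $E$, and the map $(\la,E)\mapsto\la^E$ is injective by \eqref{free}. Therefore
\begin{equation}\label{bound1}
\BP_t[\CE_1]\le\BP_t[\CE']\,\ee^{tv}\,2^{-g+\nu}.
\end{equation}

The graph $Q$ has at most $\kappa\sqrt d$ edges. So for some $i$ the set $L=(A^++e_i)\setminus G^-$ has size $q\le\kappa/\sqrt d$. The set $B=G^-\setminus(A^++e_i)$ has $g-\kappa+q$ points. We now use only the sets
\[
E=\bigl((A^++e_i)\cap G\bigr)\cup B',\qquad B'\subset B.
\]
By \eqref{free} the diagram $\la^E$ determines $B'$, hence all of $E$ except $E\cap L$. So it comes from at most $2^q$ pairs $(\la,B')$.

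Fix a maximum matching. At least $\nu-2q$ of its edges $(x,y)$ satisfy $x+e_i\notin L$ and $y\notin L$. For these edges $x+e_i\in G^-$ and $y\notin G^-$, so all the points $x+e_i$ and $y$ are distinct. Each edge has an end in $\CC$. If it is $x$, then $x+e_i$ is free and occupied in $\la^E$. If it is $y$, then $y$ is free and vacant in $\la^E$. Given all levels except $k+1$, the events that one of these two alternatives holds are independent for different edges, and each has probability at most $0.76$. The event $\CE'$ is determined by the conditioning. Hence
\begin{equation}\label{bound2}
\BP_t[\CE_1]\le\BP_t[\CE']\,\ee^{tv}\,2^{-g+\kappa}\,0.76^{\,\nu-2q}.
\end{equation}
Use \eqref{bound1} if $\nu\le0.75\kappa$ and \eqref{bound2} otherwise. In both cases $\BP_t[\CE_1]\le\BP_t[\CE']\ee^{tv}2^{-g+0.75\kappa}$, and the lemma follows.
\end{proof}

The lemma also holds for islands, with levels $k$ and $k+1$ exchanged and $\ee^{tv}$ replaced by $1$. A point reflection exchanging $X$ and $Y$ turns raising into \textit{lowering}, which vacates the top occupied point on each chosen line. We only have to check that this point lies in $\BN_0^d$.

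The vertices of $Y$ with a non-positive coordinate are $2$-linked to infinity through occupied vertices. It follows that an island lies in $\BN_0^d$ and that its $Y$-vertices have positive coordinates. Suppose that the line parallel to $e_i$ through an $X$-vertex of the island has a vacant point $z$ with $z_i=0$. The vertices of $\Gamma$ lying weakly above $z$ are vacant and span a connected subgraph, which has no boundary edge by \eqref{fits}. So they all belong to the island. One of them is a $Y$-vertex with zero $i$-th coordinate, a contradiction.

We say that a droplet has \textit{type} $(y,\ell,v)$ if $y\in G$, $\diam W=\ell$ and $|G|=v$. Types of islands are defined symmetrically. Note that $\ell\ge2$ and $v\le d^{\ell+1}$.

\begin{proposition}\label{prop:sparse}
Let $t$ be small and $k\le2h$. Conditionally on $\CT_k$, the probability that there are distinct minor droplets of level $k$ with given types $(y_j,\ell_j,v_j)$, $1\le j\le s$, is at most
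\begin{equation}\label{sparse}
\prod_{j=1}^s\exp\bigl(-\sqrt d\,\ell_j-\delta v_j/h\bigr).
\end{equation}
The same bound holds, without conditioning, for islands.
\end{proposition}

\begin{proof}
Let $\CE_s$ be the event in question intersected with a fixed value of $\CT_k$. Raising the $s$-th droplet maps $\CE_s$ into $\CE_{s-1}$, which is determined by level $k$. So it suffices to show that $\BP_t[\CE_s]/\BP_t[\CE_{s-1}]$ is at most the last factor in \eqref{sparse}. We drop the index $s$ from the type and split $\CE_s$ according to $g$. By Lemma~\ref{lem:geometry} and \eqref{lines}, $g\ge\max(d\ell/5,\,v/(3h))$.

Suppose first that $tv\le g/20$. Lemma~\ref{lem:Peierls} with the uniform field and $D=g$ gives the factor $\ee^{g/20}2^{-0.2g}\le\ee^{-g/12}$. Its sum over $g$ is less than half of the required bound. For islands the factor $\ee^{tv}$ is absent, so this case covers all $g$.

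Now let $tv>g/20$. By \eqref{lines} and the Loomis--Whitney inequality $v^{d-2}\le g^{d-1}$, so $v>(20t)^{1-d}$. Thus $g=O_d(h^{d-2})$ and $ch^{d-1}\le|A|\le(1-\eps)a$. Let a prime denote deletion of the last coordinate, and put $\tilde A=(A'+[0,1]^{d-1})/h$. These sets lie in a fixed cube and have bounded perimeter, because $|A\triangle(A+e_j-e_d)|\le2g$. So their indicators form a precompact family in $L^1$.

We use the Wulff inequality, see \cite{FMP}. It states that for a convex body $K\subset\BR^m$ and a bounded measurable set $E$,
\[
\sup_\omega\int_E\dive\omega\ge m(\vol K)^{1/m}(\vol E)^{1-1/m},
\]
where $\omega$ runs over smooth maps $\BR^m\to K$ that are constant outside a compact set. Take $m=d-1$ and $K=\CS'$, so that $\vol K\ge(1-\eps/2)/(d-1)!$. For each $E$ in the $L^1$ closure of our family we have $c\le\vol E\le(1-\eps)/(d-1)!$, so the right-hand side exceeds $(d-1)\vol E$. By compactness there is a finite set of maps $\omega$, independent of $t$, such that each $\tilde A$ satisfies
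\[
\int_{\tilde A}\dive\omega\ge(d-1)\vol\tilde A+c
\]
for one of them. For small $t$ the formula $w(z)'=\omega(z'/h)$ defines a field. By \eqref{divergence} and \eqref{scales},
\[
g-\Delta(W)=h^{d-2}\int_{\tilde A}\dive\omega+O_d(h^{d-3}),\qquad tv=(d-1)\log2\cdot h^{d-2}\vol\tilde A+O_d(h^{d-3}).
\]
Hence $\ee^{tv}2^{-(g-\Delta(W))}\le\exp(-ch^{d-2})$. Split the event further according to $\omega$ and $D=\lceil\Delta(W)\rceil$, and apply Lemma~\ref{lem:Peierls} to each of the polynomially many parts. The total factor is at most $\exp(-ch^{d-2})$. This is small enough when $\delta$ is small, since $\ell=O(h)$ and $v=O_d(h^{d-1})$.
\end{proof}

\section{The facet}\label{sec:facet}

Let $\theta_k(\la)$ be the fraction of vacant points in $V_k$. Give the edge $(y-e_i,y)$ the weight $y_i$. The total weight is then $k+d$ at each point of $V_k$ and $k+1$ at each point of $V_{k+1}$, so double counting gives $\theta_k\le\theta_{k+1}$. The \textit{height}
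\begin{equation}\label{height}
H(\la)=\min\{k:\theta_k(\la)\ge1/4\}
\end{equation}
is an increasing functional of $\la$. We call $\la$ \textit{flat} if
\[
\theta_{H-1}\le5\eps,\qquad|\theta_H-\tfrac12|\le5\eps,\qquad\theta_{H+1}\ge1-5\eps.
\]

\begin{thm}\label{th:facet}
For small $t$ there is an event $\CG_t$ with $\BP_t[\CG_t]\ge1-\exp(-ch^{d-2})$ on which $\la$ is flat, $|(H/h)^d-1|\le2\eps$, and $H$ is the lowest level that has a giant droplet.
\end{thm}

\begin{proof}
Let $\CG_t$ be the event that $|d!\,N/h^d-1|\le\eps$ and that the following holds for each $k\in[h/2,2h]$.
\begin{enumerate}
\item[(a)] The sizes $v$ of the minor droplets of level $k$ add up to at most $a_k/d$, and so do those of the islands.
\item[(b)] The numbers of occupied and of vacant free points in $V_k$ differ by at most $a_k/d$.
\end{enumerate}
The condition on $N$ is covered by Corollary~\ref{cor:weight}, and (b) by Hoeffding's inequality. For (a), write $\exp(\frac\delta{2h}\sum v)=\prod(1+(\ee^{\delta v/2h}-1))$ and expand the product. Proposition~\ref{prop:sparse} gives
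\[
\BE\exp\Bigl(\frac\delta{2h}\sum v\Bigr)\le\exp\Bigl(\frac\delta{2h}\,a_{k+1}\sum_{\ell\ge2}d^{2\ell+2}\ee^{-\sqrt d\,\ell}\Bigr)\le\exp\Bigl(\frac{\delta a_k}{4dh}\Bigr).
\]
So (a) fails with probability at most $2\exp(-\delta a_k/(4dh))$.

Let $\la\in\CG_t$. If a level $k\in[h/2,2h]$ has no giant droplet, then $\theta_k\le1/d$ by (a), and so $N\ge(1-1/d)k^d/d!$. On the other hand, a giant droplet of level $k$ requires $a_k>(1-\eps)a$. Hence the lowest level $k$ with a giant droplet $W$ satisfies $|(k/h)^d-1|\le2\eps$, and $W$ covers a fraction at least $1-4\eps$ of both $V_k$ and $V_{k+1}$.

By (a) for level $k-1$, we have $\theta_{k-1}\le1/d$, and at most $a_k/d$ points of $V_k$ have a vacant lower neighbor. By \eqref{fits}, a cluster of occupied vertices of $Y$ cannot cross the boundary of $W$. So the occupied vertices of $G$, and their lower neighbors, lie in islands. Thus $\theta_{k+1}\ge1-5\eps$, and all but $5\eps a_k$ points of $V_k$ are free. Together with (b) this shows that $H=k$ and that $\la$ is flat.
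\end{proof}

Theorem~\ref{th:facet} confines $H$ only to an interval whose length is proportional to $h$. To do better we use a form of cluster swapping \cite{Sheffield}.

\begin{lemma}\label{lem:swap}
For each $i$ there is a map $(\la,\la')\mapsto(\mu,\mu')$ of pairs of diagrams which preserves $\BP_t\otimes\BP_t$ and satisfies, with $U=U(\la)$ and $U'=U(\la')$,
\[
U+e_i\subset U(\mu)\subset(U+e_i)\cup U',\qquad U\cap(U'-e_i)\subset U(\mu')\subset U'-e_i.
\]
\end{lemma}

\begin{proof}
Let $K$ be the union of the nearest-neighbor components of $U'\setminus(U+e_i)$ that meet the hyperplane $x_i=0$. Both $(U+e_i)\cup K$ and $U'\setminus K$ are up-sets, and the second one avoids this hyperplane. Define $\mu$ and $\mu'$ by $U(\mu)=(U+e_i)\cup K$ and $U(\mu')=(U'\setminus K)-e_i$. The inclusions are clear, and $N(\mu)+N(\mu')=N(\la)+N(\la')$.

The set $U(\mu)\setminus(U(\mu')+e_i)$ is the union of $K$ and $(U+e_i)\setminus U'$, and no edge joins these two sets. So $K$ is recovered from $(\mu,\mu')$ as the union of the components meeting $x_i=0$. The map is therefore injective, and it permutes the finitely many pairs of each total weight.
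\end{proof}

\begin{thm}\label{th:two-point}
For small $t$ and all $k$,
\[
\BP_t[H\le k]\;\BP_t[H\ge k+2]\le\exp(-ch^{d-3}).
\]
\end{thm}

The idea is that if both probabilities were large, two swaps would cheaply translate a giant droplet by $e_1-e_2$. After a number of translations of order $h$ the droplet would be pushed out of the orthant.

\begin{proof}
By Theorem~\ref{th:facet} we may assume that both events meet $\CG_t$. Then $k+1\le2h$ and $a_k\le(1+3\eps)a$, so level $k$ has at most one giant droplet. It suffices to bound $\pi=\frac12\BP_t[\CL]\,\BP_t[\CU]$, where
\[
\CL=\CG_t\cap\{H\le k\},\qquad\CU=\{\CT_{k+1}=\varnothing\}\supset\CG_t\cap\{H\ge k+2\}.
\]
For $S\subset Y$ put $\Phi(S)=\sum_{y\in S}10^{-y_1}$. Let $\CL_s$ be the event that level $k$ has a giant droplet with $\Phi(G)\le2^{-s}a_{k+1}$. We claim that
\begin{equation}\label{drift}
\BP_t[\CL_{s+1}]\ge\pi\,\BP_t[\CL_s]-2\BP_t[\CG_t^c].
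\end{equation}
This proves the theorem. Indeed, $\CL_0\supset\CL$ and $\pi\le1/2$, so $\BP_t[\CL_s]\ge\pi^{s+1}-4\BP_t[\CG_t^c]$. For $s=\lceil10h\rceil$ the event $\CL_s$ is empty, because $\Phi(G)\ge10^{-k-1}$. Hence $\pi^{s+1}\le4\exp(-ch^{d-2})$.

To prove \eqref{drift}, take independent $\la,\la',\la''$ with law $\BP_t$ and vacant sets $U,U',U''$. Apply Lemma~\ref{lem:swap} with $i=1$ to $(\la,\la')$, and let $\mu$ be the first output. Apply it with $i=2$ to $(\la'',\mu)$, and let $\nu$ be the second output. Then $\nu$ has law $\BP_t$, and
\begin{equation}\label{sandwich}
U''\cap(U+e_1-e_2)\subset U(\nu)\subset\bigl(U\cup(U'-e_1)\bigr)+e_1-e_2.
\end{equation}

Condition on a value of $\CT_k(\la)$ for which $\la\in\CL_s$, and on $\la'\in\CU$. Let $G_0$ be the $Y$-part of the giant droplet of $\la$. By \textit{pieces} we mean the sets $G$ of the minor droplets of $\la$ of level $k$, and the sets $G-e_1$ of the droplets of $\la'$ of level $k+1$. A \textit{chain} from $y$ is a sequence of distinct pieces in which the first contains $y$ and each meets the next. Its \textit{length} $\ell$ is the sum of the diameters of the corresponding droplets.

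Let $\Sigma(y)$ be the sum of $(10d^2)^\ell$ over all chains from $y$. To specify a chain it is enough to give, for each piece, the diagram it comes from, its diameter, its size and a vertex it shares with the next piece. So by Proposition~\ref{prop:sparse} the conditional expectation of $\Sigma(y)$ is at most
\[
\sum_{j\ge1}\Bigl(2\sum_{\ell\ge2}d^{2\ell+2}(10d^2)^\ell\ee^{-\sqrt d\,\ell}\Bigr)^j\le\frac1{100}.
\]
Let $G_1$ be the union of $G_0$ and of all chains from its points. The last piece of a chain of length $\ell$ from $y$ contributes at most $10^{-y_1}(10d^2)^\ell$ to $\Phi$. Thus $\Phi(G_1)\le\sum_{y\in G_0}10^{-y_1}(1+\Sigma(y))$. By Markov's inequality, with conditional probability at least $1/2$,
\begin{equation}\label{chains}
\Phi(G_1)\le1.1\,\Phi(G_0),\quad\text{and no chain has length exceeding }\sqrt h.
\end{equation}

Suppose that $\la\in\CL_s$, $\la'\in\CU$, $\la''\in\CL$, that \eqref{chains} holds, and that $\la,\nu\in\CG_t$. This has probability at least the right-hand side of \eqref{drift}. It remains to show that $\nu\in\CL_{s+1}$.

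Both $\la$ and $\la''$ are flat with $H\le k$. So the left inclusion in \eqref{sandwich} gives $\theta_{k+1}(\nu)\ge1-11\eps$. As $\nu\in\CG_t$, it follows that $H(\nu)\le k$, and $\nu$ has a giant droplet $W(K)=A\cup G$ of level $k$. By \eqref{lines}, on each line parallel to $e_1-e_2$ the extreme points of $G$ lie in the rim, hence in $\Gamma(K)$. Therefore $\diam\Gamma(K)\ge ch$ and $\Phi(G)\le\frac{10}9\Phi(\Gamma(K))$.

Put $\tilde K=K-e_1+e_2$. By the right inclusion in \eqref{sandwich}, for each $x\in\tilde K$ the set $\Gamma(x)$ lies in $G_0$ or in a piece. The set $\tilde K$ is $2$-linked and has diameter at least $ch$, while all chains are short. So some $\Gamma(x)$ lies in $G_0$, and then $\Gamma(\tilde K)\subset G_1$. We conclude that
\[
\Phi(G)\le\tfrac{10}9\Phi(\Gamma(K))=\tfrac19\Phi(\Gamma(\tilde K))\le\tfrac12\Phi(G_0).\qedhere
\]
\end{proof}

\section{Inequivalence of ensembles}\label{sec:ensembles}

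Let $\CA(k,n)$ be the set of flat diagrams of height $k$ and weight $n$. Fix a small $\eta=\eta(d,\eps)>0$. For large $k$, let $I_k$ be the set of those $n$ for which
\begin{equation}\label{Ik}
\BP_t[\CA(k,n)]\ge\exp(-\eta k^{d-3})\quad\text{for some $t$ with }|(k/h)^d-1|\le2\eps.
\end{equation}
By Corollary~\ref{cor:weight} every $n\in I_k$ equals $(1+O(\eps))k^d/d!$.

The probability $\BP_t[H\le k]$ is continuous in $t$. By Theorem~\ref{th:facet} it is close to $1$ for $h=k/2$ and close to $0$ for $h=2k$. Choose $t_k$ in between at which it equals $1/2$. By Theorem~\ref{th:two-point}, each of the heights $k$ and $k+1$ then has probability $1/2+o(1)$. Only $O_d(k^d)$ weights are typical, so Theorem~\ref{th:facet} gives
\begin{equation}\label{coexistence}
\BP_{t_k}[\la\text{ is flat},\ H=j,\ N\in I_j]\to\tfrac12\qquad\text{for }j=k,\,k+1,\quad\text{as }k\to\infty.
\end{equation}
In particular, the sets $I_k$ are not empty. Put $b_k=\max I_k-\min I_k+1$.

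\begin{lemma}\label{lem:gaps}
For large $k$ we have $\min I_{k+2}-\max I_k\ge(2-31\eps)a_k$. Consequently, for large $K$,
\begin{equation}\label{widths}
\sum_{k\le K}b_k\le C\eps K^d/d!.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $n\in I_k$, $n'\in I_{k+2}$ and $n'-n<(2-31\eps)a_k$. Let $t$ and $t'$ be the corresponding parameters in \eqref{Ik}, and put $\CA=\CA(k,n)$ and $\CA'=\CA(k+2,n')$. Then
\begin{equation}\label{product}
\BP_t[\CA]\,\BP_{t'}[\CA']\ge\exp(-3\eta k^{d-3}).
\end{equation}
If $t'\ge t$, then $\BP_t[H\ge k+2]\ge\BP_{t'}[\CA']$ by the FKG inequality. For small $\eta$ this contradicts Theorem~\ref{th:two-point}.

Let $t'<t$. For $\la\in\CA$ and $\la'\in\CA'$, flatness on the levels $k,k+1,k+2$ gives $|\la'\setminus\la|\ge(2-30\eps)a_k$. Hence $|\la\setminus\la'|\ge\eps a_k$. Since
\[
\BP_t\{\la\}\,\BP_{t'}\{\la'\}=\BP_t\{\la\cap\la'\}\,\BP_{t'}\{\la\cup\la'\}\,\ee^{-(t-t')|\la\setminus\la'|},
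\]
the four functions theorem bounds the left-hand side of \eqref{product} by $\exp(-(t-t')\eps a_k)$. Thus $(t-t')a_k\le3\eta k^{d-3}/\eps$, and
\[
\BP_t[\CA']\ge\BP_t[\CA']\,\BP_{t'}[\CA]=\BP_t[\CA]\,\BP_{t'}[\CA']\,\ee^{-(t-t')(n'-n)}\ge\exp(-9\eta k^{d-3}/\eps).
\]
For small $\eta$ this again contradicts Theorem~\ref{th:two-point}.

We have shown that $\max I_{k+2}-\max I_k\ge b_{k+2}-1+(2-31\eps)a_k$. Sum this over $k\le K$. The left-hand side telescopes to at most $(2+C\eps)K^d/d!$, while $\sum_{k\le K}a_k\sim K^d/d!$. This gives \eqref{widths}.
\end{proof}

We can now prove the principal result.

\begin{thm}\label{th:inequivalence}
For every $\eps>0$ there is $d_0$ such that the following holds for each $d\ge d_0$.
\begin{enumerate}
\item[\textup{(i)}] There are $c>0$ and a set $\CN\subset\BN$ of lower density at least $1-\eps$ such that
\[
\sup_{t>0}\BP_t[N=n]\le\exp\bigl(-cn^{1-3/d}\bigr),\qquad n\in\CN.
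\]
\item[\textup{(ii)}] Along some sequence $t\downarrow0$, the weight $N$ lies with probability $1/2+o(1)$ in each of two intervals. These intervals have length at most $\eps a$ and are at distance at least $(1-\eps)a$, where $a$ is defined in \eqref{scales}. In particular, $N$ is not asymptotically normal as $t\downarrow0$ under any centering and scaling.
\end{enumerate}
\end{thm}

\begin{proof}
It is enough to prove both claims with $C\eps$ in place of $\eps$.

(i) Let $\CN$ consist of all sufficiently large $n$ that lie in no $I_k$. If $I_k$ meets $[1,x]$, then $k^d/d!\le2x$. So by \eqref{widths} the complement of $\CN$ has upper density at most $C\eps$.

Let $n\in\CN$, and fix a small $t_0$. For $t\ge t_0$ we have $\BP_t[N=n]\le p_d(n)\ee^{-t_0n}\le\ee^{-cn}$. If $t<t_0$ and $|d!\,n/h^d-1|>\eps$, we apply Corollary~\ref{cor:weight} and note that $h^{d-1}+tn\ge n^{1-1/d}$. In the remaining case $h$ is of order $n^{1/d}$. Then Theorem~\ref{th:facet} and the definition of $I_k$ give
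\[
\BP_t[N=n]\le\exp(-ch^{d-2})+\sum_{h/2\le k\le2h}\exp(-\eta k^{d-3}),
\]
as required.

(ii) By \eqref{widths} there are infinitely many $k$ with $b_k+b_{k+1}\le C\eps a_k$. Take $t=t_k$ for these $k$, so that $a_k=(1+O(\eps))a$. By the FKG inequality, $\BP_t[\,\cdot\mid H\le k]$ is stochastically smaller than $\BP_t[\,\cdot\mid H>k]$. By Strassen's theorem \cite{Strassen} and \eqref{coexistence}, there are therefore flat diagrams $\la\subset\la'$ of heights $k$ and $k+1$ whose weights lie in $I_k$ and $I_{k+1}$. Flatness gives $N(\la')-N(\la)\ge(1-20\eps)a_k$. So the convex hulls of $I_k$ and $I_{k+1}$ are the required intervals.
\end{proof}

\begin{corollary}\label{cor:oscillation}
Let $d$ be sufficiently large. For every large $n\in\CN$ there are $t\in(0,1)$ and integers $n/2\le n_1<n<n_2\le2n$ such that $p_d(m)\ee^{-tm}$ attains its maximum over $m$ both at $n_1$ and at $n_2$, while
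\begin{equation}\label{dip}
p_d(n)\ee^{-tn}\le\exp\bigl(-cn^{1-3/d}\bigr)\,p_d(n_1)\ee^{-tn_1}.
\end{equation}
Consequently the sequence $p_d(n)$ is not eventually log-concave. Moreover,
\begin{equation}\label{no-formula}
\limsup_{n\to\infty}\frac{|\log p_d(n)-f(n)|}{n^{1-3/d}}>0
\end{equation}
whenever $f$ is eventually concave, and whenever $f$ is a finite real linear combination of functions $n^\alpha(\log n)^j$.
\end{corollary}

\begin{proof}
Take a supporting line at $n$ of the least concave majorant of $\log p_d$. Its slope $t$ is positive and tends to zero as $n\to\infty$, because $\log p_d(m)$ has order $m^{1-1/d}$. The line touches the graph of $\log p_d$ at some points $n_1\le n\le n_2$. These points are modes of $N$ under $\BP_t$. By Corollary~\ref{cor:weight} they have probability at least $ch^{-d}$, and both equal $(1+O(\eps))h^d/d!$. Comparison with Theorem~\ref{th:inequivalence}(i) gives \eqref{dip}, which also shows that $n_1<n<n_2$.

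Thus $\log p_d(n)$ lies at least $cn^{1-3/d}$ below the chord between $n_1$ and $n_2$. A concave function lies above its chords, which proves \eqref{no-formula} in the first case. In the second case, if \eqref{no-formula} failed, the leading term of $f$ would be a positive multiple of $n^{1-1/d}$. Then $f$ would be eventually concave.
\end{proof}

\begin{remark*}
By the proof, the points where $\log p_d$ touches its concave majorant lie, from some point on, in the sets $I_k$. These sets are short on average, and the $k$-th of them is near $k^d/d!$. In this sense the oscillations are approximately periodic in $n^{1/d}$, as was observed for $d=4$ in \cite{DG}.
\end{remark*}

\section{Non-existence of a growth process}\label{sec:growth}

Suppose that a sequence of random diagrams, Markovian or not, grows by one box at each step and has law $\muni{n}$ at time $n$. Then the probability of every increasing event is monotone in $n$. We show that this fails for the simple events $\CB_M=\{\la:(M-1)e_1\in\la\}$, which say that the first row has at least $M$ boxes.

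\begin{thm}\label{th:no-growth}
Let $d$ be sufficiently large. For every large $n\in\CN$ there are $n'\in(n,2n]$ and $M\le n$ such that
\[
\muni{n}(\CB_M)\ge\exp\bigl(cn^{1-3/d}\bigr)\,\muni{n'}(\CB_M)>0.
\]
Hence for no $n_0$ do there exist random diagrams $\la(n_0)\subset\la(n_0+1)\subset\cdots$ such that each $\la(n)$ is uniform on $\CP_n$.
\end{thm}

\begin{proof}
Take $t,n_1,n_2$ from Corollary~\ref{cor:oscillation}, and put $n'=n_2$ and $M=n-n_1$. Lengthening the first row by $M$ boxes is an injection of $\CP_{n_1}$ into $\CP_n\cap\CB_M$. So by \eqref{dip},
\[
\muni{n}(\CB_M)\ge p_d(n_1)/p_d(n)\ge\exp\bigl(-tM+cn^{1-3/d}\bigr).
\]

Let $R=\lceil\sqrt n\,\rceil$, and remove from $\la\in\CP_{n'}\cap\CB_M$ all boxes with $x_1\ge R$. As in \eqref{far}, there are $\exp(O_d(\sqrt n\log n))$ possibilities for the removed part. What remains is a diagram of weight at most $n'-M+R$. The sequence $p_d$ does not decrease, and the maximality at $n'$ gives $p_d(n'-M+R)\le p_d(n')\ee^{t(R-M)}$. Hence
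\[
\muni{n'}(\CB_M)\le\exp\bigl(-tM+O_d(\sqrt n\log n)\bigr).
\]
Since $\sqrt n\log n=o(n^{1-3/d})$, the theorem follows.
\end{proof}

\begin{remark*}
For $\CA\subset\CP_n$ let $\CA^\uparrow$ be the set of diagrams obtained by adding a box to a member of $\CA$. A one-box coupling of $\muni{n}$ and $\muni{n+1}$ exists if and only if $\muni{n+1}(\CA^\uparrow)\ge\muni{n}(\CA)$ for all $\CA$, see \cite[Sec.~6]{Yakubovich}. So in high dimension this \textit{normalized matching property} fails for infinitely many $n$.
\end{remark*}

\section{Concluding remarks}\label{sec:remarks}

The threshold $d_0$ produced by our proofs is very large. The results do not cover solid partitions, and they say nothing about one-box growth for $d=2$ or $d=3$. Integer-valued surfaces of dimension three or more are generally expected to have facets, so we conjecture that Theorems~\ref{th:inequivalence} and~\ref{th:no-growth} hold for all $d\ge4$, with some positive density in place of $1-\eps$ and suitable constants in part (ii) of Theorem~\ref{th:inequivalence}.

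Two questions remain open even for large $d$. We proved only a lower bound for the amplitude of the oscillations. It is probably sharp, since $n^{1-3/d}$ is the Gaussian cost of redistributing the boxes of one layer over the curved part of the surface. Also, Theorem~\ref{th:facet} concerns the grand canonical measure. A matching upper bound for the amplitude would carry it over to $\muni{n}$.

\appendix
\section{Counting down-sets in a cube}\label{sec:appA}

Here we prove Lemma~\ref{lem:cube}. Let $f=F/m$ and $r=\lceil3\log_2m\rceil$, and number the directions so that $F_1+\dots+F_r\le rf$.

\smallskip\noindent\textit{Reduction to few uncertain points.} For $c\in\{0,1\}^r$ let $\Lambda_c$ be the set of points of the cube with $x_i\equiv c_i\pmod2$ for all $i\le r$. For an interior point $x$ let $e(x)$ be the sum of those $e_i$, $i\le r$, for which this congruence fails. Then $x\pm e(x)\in\Lambda_c$. So the trace of $\xi$ on $\Lambda_c$ decides whether $x\in\xi$, unless $x-e(x)\in\xi$ and $x+e(x)\notin\xi$.

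In the undecided case a monotone path between these two points crosses a face. For uniform $c$, the expected number of undecided points is therefore at most $F_1+\dots+F_r\le rf$. Also, $\Lambda_c$ is a union of planar slices in the last two directions, and on average these slices contain at most $2^{-r}F$ faces. So for each $\xi$ there is $c$ with at most $3rf$ undecided points and at most $3\cdot2^{-r}F$ such faces. By \eqref{planar}, at most $2^r\exp(3f/m^2)$ pairs consisting of such a $c$ and a trace on $\Lambda_c$ occur.

Fix one pair. Let $\xi$ be uniform among the down-sets compatible with it and with the boundary trace, and let $\xi_x$ be the indicator of $x\in\xi$. These indicators are constant outside a set $U$ of at most $3rf$ interior points. It suffices to show that the entropy of $\xi$ satisfies
\begin{equation}\label{entropy-goal}
\Ent(\xi)\le\bigl(\log2+Cr^2m^{-33/32}\bigr)f.
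\end{equation}

\smallskip\noindent\textit{Random exposure.} Let $S$ be an independent random subset of the cube with density $s$, and let $\varphi(s)$ be the derivative in $s$ of the mean entropy of the restriction $\xi_S$. With $I$ denoting mutual information,
\[
\varphi(s)=\sum_x\BE\Ent(\xi_x\mid\xi_{S\setminus\{x\}}),\qquad-\varphi'(s)=\sum_{x\ne y}\BE\,I(\xi_x;\xi_y\mid\xi_{S\setminus\{x,y\}}).
\]
Thus $\varphi$ does not increase, $0\le\varphi\le3rf$, and $\Ent(\xi)=\int_0^1\varphi$.

Let $\chi$ be the binary entropy function, and let $\chi_*(p)=\chi(\min(p,1/2))$. The function $\chi_*$ is concave, and $\chi(p)=\chi_*(p)+\chi_*(1-p)-\log2$. Sum this identity along a line of the cube, and pair the term $\chi_*(1-p)$ of each point with the term $\chi_*(p)$ of the next. The two unpaired end terms, together with one summand $-\log2$, give $\log2$ if the line contains a face and $0$ otherwise. Now sum over all lines, and use Jensen's inequality to remove one more point from each conditioning. We obtain
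\begin{equation}\label{edges}
\varphi(s)\le f\log2+\frac1m\sum_{y=x+e_i}\BE\psi_{xy},\qquad\psi_{xy}=\chi_*(\alpha)+\chi_*(\beta)-\log2.
\end{equation}
Here $\alpha$ and $\beta$ are the conditional probabilities of $x\notin\xi$ and of $y\in\xi$ given $\xi_{S\setminus\{x,y\}}$. The conditional probability of a face at $(x,y)$ is $\gamma=1-\alpha-\beta$. Note that $\psi_{xy}\le\chi(\min(\alpha,\beta))$. We estimate \eqref{edges} in two ways.

\smallskip\noindent\textit{First estimate.} Let $I$ be the mutual information of $\xi_x$ and $\xi_y$ under this conditional law. We claim that
\[
\psi_{xy}\le C\log m\cdot I+m^{-2}\gamma.
\]
By symmetry assume $\beta\le\alpha$. Since $y\in\xi$ forces $x\in\xi$, we have $I\ge-\beta\log(1-\alpha)$. Also $\psi_{xy}\le\beta\log(\ee/\beta)$. If $\alpha\le1/10$, then $\psi_{xy}<0$. If $\alpha>1/10$ and $\beta\ge m^{-6}$, then $\psi_{xy}\le C\log m\cdot I$. If $\beta<m^{-6}$ and $\gamma\ge\sqrt\beta$, then $\psi_{xy}\le m^{-2}\gamma$. In the remaining case $1-\alpha\le2\sqrt\beta$, so $\psi_{xy}\le3I$. This proves the claim.

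The sum of $\BE\gamma$ over all edges is $F$. So the non-increasing function $u=\varphi-(\log2+m^{-2})f$ satisfies $u\le-Crm^{-1}u'$. With $s_1=m^{-3/2}$, integration over the part of $[s_1,1]$ where $u\ge0$ gives
\begin{equation}\label{tail}
\int_{s_1}^1u\le Crm^{-1}\max(u(s_1),0).
\end{equation}

\smallskip\noindent\textit{Second estimate.} There is $s\le s_1$ with $-\varphi'(s)\le3rfm^{3/2}$. For this $s$ put $c_{xy}=\Cov(\xi_x,\xi_y\mid\xi_S)$. Pinsker's inequality gives $\sum_{x\ne y}\BE c_{xy}^2\le3rfm^{3/2}$. For $x\in U$, the Cauchy--Schwarz inequality applied to $\xi_x$ and to the mean of its upper neighbors gives
\[
\Bigl(\frac1m\sum_ic_{x,x+e_i}\Bigr)^2\le\frac1m+\frac1{m^2}\sum_{i\ne j}c_{x+e_i,x+e_j}.
\]
Distinct triples $(x,i,j)$ give distinct ordered pairs on the right. By Cauchy--Schwarz again, the expected sum of the right-hand side over $x\in U$ is at most $6rfm^{-1/4}$. Therefore
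\[
\frac1m\sum_{x\in U}\sum_i\BE c_{x,x+e_i}\le5rfm^{-1/8}.
\]
For $y=x+e_i$ we have $\BE c_{xy}=(1-s)^2\BE\alpha\beta$ and $\psi_{xy}\le2(\alpha\beta)^{1/4}$, and $\psi_{xy}\le0$ if $x\notin U$. H\"older's inequality and \eqref{edges} now give $u(s_1)\le u(s)\le Crfm^{-1/32}$.

Combining this with \eqref{tail} and with $\int_0^{s_1}\varphi\le3rfm^{-3/2}$, we obtain \eqref{entropy-goal}.\qed

\section{List of notation}\label{sec:appB}

\begin{center}
\begin{tabular}{p{0.18\textwidth} p{0.58\textwidth} l}
Notation & Description & Reference\\
\hline
$\BP_t$, $Z(t)$ & Grand canonical measure and its normalization & \eqref{gc}\\
$a_k$, $h$, $a$ & Size of level $k$; approximate height and area of the facet & \eqref{scales}\\
$X$, $Y$, $\Gamma$ & Levels $k$ and $k+1$ of $\BZ^d$ and the graph between them & Sec.~\ref{sec:regions}\\
$W=A\cup G$, $g$ & A region and its number of boundary edges per direction & Sec.~\ref{sec:regions}\\
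$\CS$, $\Delta(W)$ & Allowed edge weights; weight of the boundary & \eqref{S}, \eqref{divergence}\\
$U(\la)$, $\CT_k$ & Vacant points; giant droplets of level $k$ & Sec.~\ref{sec:droplets}\\
$\theta_k$, $H$ & Vacant fraction of level $k$; height & \eqref{height}\\
$\CG_t$ & The typical event & Th.~\ref{th:facet}\\
$I_k$, $\CN$ & Weights attainable at height $k$; skipped weights & \eqref{Ik}, Th.~\ref{th:inequivalence}
\end{tabular}
\end{center}

\end{document}
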